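\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{dfn}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hoffman's Bound Gives the Order of the Commuting Quantum Chromatic Number of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Hoffman's eigenvalue bound holds for the commuting quantum chromatic number $\chi_{qc}$:
\[
1+\frac{\mu_1}{|\mu_n|}\le\chi_{qc}(G)\le\chi(G).
\]
For a random $d$-regular graph the left side is about $\sqrt d/2$ and the right side is about $d/(2\ln d)$. We prove that Hoffman's bound gives the correct order of $\chi_{qc}$. More generally, for an absolute constant $C$, every graph of maximum degree $\Delta$ and girth at least $C\Delta$ satisfies
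\[
\chi_{qc}(G)\le C\sqrt{\Delta}.
\]
Thus commuting operator strategies have a nearly quadratic advantage in the coloring game on almost all regular graphs of large fixed degree, and on sparse Erd\H{o}s--R\'enyi graphs. The proof rests on a general theorem that turns local algorithms with pairwise independent messages into perfect commuting operator strategies.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph with $n$ vertices and maximum degree $\Delta\ge1$. Write $A$ for its adjacency matrix and $\mu_1\ge\ldots\ge\mu_n$ for the eigenvalues of $A$. We put $[c]=\{1,\ldots,c\}$ and abbreviate ``with probability tending to $1$ as $n\to\infty$'' to a.a.s.

In the coloring game, two separated players each receive a vertex and reply with a color. Equal vertices must get equal colors and adjacent vertices different colors. Classical players need $\chi(G)$ colors to win with certainty. Players with finite-dimensional entanglement need $\chi_q(G)$ colors \cite{cameron}, and players with commuting measurements on an arbitrary Hilbert space need $\chi_{qc}(G)$. We work with the following description, due to Paulsen \emph{et al} \cite{paulsen}.

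\begin{dfn}[Commuting quantum $c$-coloring]\label{def:col}
A commuting quantum $c$-coloring of $G$ is a family of projectors $P_{v,j}$, $v\in V$, $j\in[c]$, in a unital $C^*$-algebra with a tracial state $\tau$, such that
\[
\sum_{j\in[c]}P_{v,j}=1\quad(v\in V),\qquad P_{u,j}P_{v,j}=0\quad(uv\in E,\ j\in[c]).
\]
The least such $c$ is $\chi_{qc}(G)$. Restricting to matrix algebras gives $\chi_q(G)$.
\end{dfn}

Elphick and Wocjan \cite{ew}, and then Wocjan, Elphick and Darbari \cite{wed}, showed that Hoffman's bounds \cite{hoffman} and several other spectral bounds for $\chi$ hold for $\chi_q$. We need only the simplest of these. It is also known for $\chi_{qc}$, and we recall the proof.

\begin{lem}\label{lem:hoffman}
We have $\chi_{qc}(G)\ge\vartheta(\overline G)\ge1+\mu_1/|\mu_n|$, where $\vartheta$ is the Lov\'asz number.
\end{lem}
\begin{proof}
The number $\vartheta(\overline G)$ is the least $t>1$ for which some positive semidefinite matrix $B$ has unit diagonal and entries $-1/(t-1)$ on the edges. For a $c$-coloring, $B_{uv}=\frac{c}{c-1}\sum_j\tau\big((P_{u,j}-\frac1c)(P_{v,j}-\frac1c)\big)$ is such a matrix with $t=c$. If $z$ is a real unit eigenvector for $\mu_1$, then $(z_uB_{uv}z_v)$ is positive semidefinite with trace $1$. Its inner product with $A$ is $-\mu_1/(t-1)$, which is therefore at least $\mu_n$.
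\end{proof}

How close are such bounds to the truth? They are exact for orthogonality graphs and for some other algebraic families \cite{wed,luo}. For a typical graph, however, they are far below $\chi$. A random $d$-regular graph has $\vartheta(\overline G)$ close to $\sqrt d/2$ \cite{bkm}, and no weighting of Hoffman's bounds can exceed $\lceil\vartheta(\overline G)\rceil$ \cite{ch}, whereas $\chi$ is close to $d/(2\ln d)$ \cite{fl}. The known large gaps between quantum and classical chromatic numbers come from specially built graphs, from the exponential gap of \cite{bct} to the unbounded gap of Ciardo and Mottet \cite{cm}. Cameron \emph{et al} \cite{cameron} asked for the quantum chromatic number of a random graph, and conjectured that it equals $\chi$.

We answer this question up to a constant factor for sparse random graphs in the commuting operator model. The answer is given by the spectral bound. It follows from an upper bound that needs neither randomness nor any assumption on the spectrum.

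\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every graph with maximum degree at most $\Delta$ and girth at least $C\Delta$ satisfies
\[
\chi_{qc}(G)\le C\sqrt\Delta .
\]
\end{thm}

The order $\sqrt\Delta$ is best possible. The best earlier bound that we know for these graphs is the classical one, $(1+o(1))\Delta/\ln\Delta$, due to Kim \cite{kim}. Our colorings act on an infinite-dimensional space, so we obtain no upper bound for $\chi_q$. Section~\ref{sec:finite} explains what does follow for that parameter.

The proof has two parts. First we show that finite-dimensional algebras placed on a graph of large girth can be glued into one tracial algebra, provided that their correlations have bounded range. Then we construct suitable algebras by running a local coloring algorithm in which the messages received by a vertex need only be pairwise independent.

The closest precedent for the first part is the work of Slofstra and Zhang \cite{sz}, who used small cancellation theory to find operator solutions of linear systems on graphs with suitable degree and girth. There the solution group supplies the trace. Our constraints are not linear, and the trace has to be constructed. We borrow the normal form for graphs of operator algebras (see Fima and Freslon \cite{ff}), and Lemma~\ref{lem:basis} is modelled on arguments about projections in geometric group theory \cite{bbf}. The second part modifies Linial's model of local computation \cite{linial}. Pairwise independence is also a familiar source of integrality gaps for convex relaxations \cite{bgmt}.

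\section{A new upper bound for \texorpdfstring{$\chi_{qc}(G)$}{the commuting quantum chromatic number}}

Colorings of the components of a graph can be combined in a tensor product, so in this section $G$ is connected. An algebra with a faithful tracial state $\tau$ carries the inner product $\ip xy=\tau(y^*x)$.

\subsection{Local systems}

\begin{dfn}[Local system]\label{def:system}
A local system of range $r$ on $G$ consists of
\begin{itemize}
\item finite-dimensional $C^*$-algebras $\cA_v$ $(v\in V)$ and $\cA_e$ $(e\in E)$ with faithful tracial states, and unital trace-preserving inclusions $\cA_e\subseteq\cA_v$ for $v\in e$;
\item orthogonal decompositions into subspaces closed under adjoints,
\begin{equation}\label{eq:system}
\cA_v=\C1\oplus\bigoplus_{S\ni v}\cH_S,\qquad
\cA_e=\C1\oplus\bigoplus_{S\supseteq e}\cH_S,
\end{equation}
where $S$ runs over the subtrees of $G$ of diameter at most $r$, and the inclusions identify summands with the same index. Summands may be zero.
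\end{itemize}
\end{dfn}

One can think of $\cH_S$ as the observables known to exactly the vertices of $S$.

\begin{thm}[Gluing theorem]\label{thm:glue}
Suppose that $G$ has girth at least $20r$ and carries a local system of range $r\ge1$. Then there is a unital $C^*$-algebra $\mathcal M$ with a tracial state, together with unital $*$-homomorphisms $\lambda_v:\cA_v\to\mathcal M$, such that $\lambda_u$ and $\lambda_v$ agree on $\cA_e$ for every edge $e=uv$.
\end{thm}

Gluing along a tree is standard. We shall glue along the universal cover of $G$, find an orthonormal basis on which multiplication acts locally, and use it to transfer left and right multiplication to $G$.

\subsection{An orthonormal basis over the universal cover}

Let $T$ be the universal covering tree of $G$ and $\Gamma$ its group of deck transformations. Pull the local system back to $T$. By the girth assumption, (\ref{eq:system}) then holds with $S$ running over subtrees of $T$.

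We use the amalgamated free product \cite{vdn,popa} in the following form. Two von Neumann algebras with faithful normal tracial states that agree on a common subalgebra $\mathcal B$ embed in a third such algebra, compatibly with the traces and with $\mathcal B$, so that every nonempty alternating product of elements orthogonal to $\mathcal B$ has trace zero. Build $T$ by attaching one leaf at a time. When $v$ is attached by the edge $e$, take the amalgamated free product with $\cA_v$ over $\cA_e$. Let $\cN$ be the $*$-algebra generated by all the $\cA_v$, and let $\tau$ be its faithful trace.

Let $w=(v_0,\ldots,v_k)$ be a walk in $T$ with edges $e_1,\ldots,e_k$. A \emph{product along} $w$ is an expression $a_0a_1\cdots a_k$ with $a_i\in\cA_{v_i}$. It is \emph{reduced} if $a_i\perp\cA_{e_i}$ at every backtrack, that is, whenever $e_i=e_{i+1}$. If $k\ge1$, it is \emph{left-centered} when $a_0\perp\cA_{e_1}$ and \emph{right-centered} when $a_k\perp\cA_{e_k}$. For $k\ge1$, let $\cK_w$ be the span of the products along $w$ with all three properties.

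\begin{lem}\label{lem:decomp}
There is an orthogonal decomposition
\begin{equation}\label{eq:decomp}
\cN=\C1\oplus\bigoplus_S\cH_S\oplus\bigoplus_w\cK_w .
\end{equation}
The group $\Gamma$ acts on $\cN$ by trace-preserving automorphisms.
\end{lem}
\begin{proof}
We first show that a reduced product along a closed walk of positive length has trace zero. Let $v$ be the vertex of the walk that was attached last, by the edge $e$, and use induction on the time at which it was attached. Cut the product at the visits to $v$. A factor at $v$ is orthogonal to $\cA_e$ unless it is the first or last factor. A stretch between two visits is also orthogonal to $\cA_e$: either it is a single factor at a backtrack, or the induction hypothesis applies to its product with any element of $\cA_e$. So we have an alternating product of at least three terms whose inner terms are orthogonal to $\cA_e$. Split the two outer terms into their components in $\cA_e$ and orthogonal to $\cA_e$. Since multiplication by $\cA_e$ preserves orthogonality to $\cA_e$, each resulting product has trace zero.

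A walk can be closed by appending a shortest path with all factors equal to $1$. Hence
\begin{equation}\label{eq:zero}
\text{every reduced, right-centered product has trace zero.}
\end{equation}

By inserting factors $1$, any product of generators becomes a product along a walk. If a factor at an end or at a backtrack lies in the adjacent edge algebra, it can be absorbed by its neighbor, which shortens the walk. By induction on the length, the spaces in (\ref{eq:decomp}) span $\cN$. This procedure and (\ref{eq:zero}) compute $\tau$ from the local data alone. So $\tau$ is $\Gamma$-invariant, and since it is faithful, $\Gamma$ acts by automorphisms.

Distinct spaces $\cH_S$ and $\cH_{S'}$ are orthogonal by (\ref{eq:system}) if $S$ meets $S'$, and otherwise by (\ref{eq:zero}) applied to the path between them. Now let $x=a_0\cdots a_k$ be one of the products spanning $\cK_w$. Let $y=b_0\cdots b_l$ be such a product along $w'\ne w$ with $l\le k$; we also allow $l=0$ with $b_0$ arbitrary. If the walks start at different vertices, joining their starting points makes $y^*x$ reduced and right-centered. If they start at the same vertex, merge $b_0^*a_0$ into one factor. Then (\ref{eq:zero}) applies unless both walks have the same first edge $e$, in which case $k\ge2$. In that case only the component of $b_0^*a_0$ in $\cA_e$ can contribute to the trace. Absorb it into $a_1$, delete the first step of both walks, and repeat. In all cases $\tau(y^*x)=0$.
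\end{proof}

From now on a \emph{summand} is one of the spaces $\cH_S$ or $\cK_w$, and an element of a summand is \emph{pure}. Each summand has a \emph{length}, a \emph{left end} $L$ and a \emph{right end} $R$, which we also attribute to its elements. For $\cH_S$ the length is $0$ and $L=R=S$. For $\cK_w$ the length is $k$, $L=\{v_0\}$ and $R=\{v_k\}$. Ends are subtrees of diameter at most $r$. Taking adjoints permutes the summands and exchanges the two ends.

\begin{lem}\label{lem:ends}
Let $\zeta$ and $\eta$ be pure.
\begin{itemize}
\item[(a)] If $R(\zeta)\cap L(\eta)=\emptyset$, then $\zeta\eta$ lies in a summand $\cK_w$ determined by the summands of $\zeta$ and $\eta$. It is longer than both, and $L(\zeta\eta)\subseteq L(\zeta)$, $R(\zeta\eta)\subseteq R(\eta)$.
\item[(b)] If $a\in\cA_u$, then the right end of every nonzero pure component of $a\zeta$ meets $R(\zeta)$. Moreover $\tau(a\zeta)=0$ unless $u\in R(\zeta)$. The mirror statement holds for $\zeta a$.
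\end{itemize}
\end{lem}
\begin{proof}
(a) Join $R(\zeta)$ to $L(\eta)$ by the shortest path, starting at $x\in R(\zeta)$, and insert factors $1$ along it. If $\zeta\in\cH_S$, regard it as a single factor at $x$. It is orthogonal to the algebra of the first edge of the path, since that edge is not in $S$. If $\zeta$ has positive length, it is right-centered, which takes care of a possible backtrack at $x$. The same applies to $\eta$.

(b) If $\zeta\in\cH_S$ and $u\in S$, then $a\zeta\in\cA_u$ and all ends of its components contain $u$. Otherwise $a\zeta$ is a sum of reduced, right-centered products along a walk from $u$ to some $s\in R(\zeta)$, so it has trace zero. Split the first factor with respect to the first edge algebra. One part gives a pure element with right end $\{s\}$. The other gives a product along the walk with its first step deleted. Repeating this, we are finally left with an element of $\cA_s$, and the ends of its pure components contain $s$.
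\end{proof}

For nonempty finite sets $X,Y$ of vertices of $T$, define the \emph{width} $\delta(X,Y)$ to be the diameter of $X\cup Y$. Enlarging either set cannot decrease the width. A sequence $\zeta_1,\ldots,\zeta_m$ of pure elements is \emph{separated} if
\[
\delta\big(R(\zeta_i),L(\zeta_{i+1})\big)>3r\qquad(1\le i<m).
\]
In that case
\begin{equation}\label{eq:sep}
\text{no set of diameter at most $r$ meets both $R(\zeta_i)$ and $L(\zeta_{i+1})$.}
\end{equation}
Lemma~\ref{lem:ends}(a) assigns a summand to the product $\zeta_1\cdots\zeta_m$. This does not depend on the bracketing: its walk follows the walks of the factors and the paths joining their ends, and crosses each intermediate subtree $S$ by a shortest path.

In each summand, take the orthogonal complement of all separated products with at least two factors, and choose an orthonormal basis of this complement. Call the chosen vectors \emph{letters}. Since $\Gamma$ permutes the summands freely, we may choose the set of letters to be $\Gamma$-invariant. A \emph{word} is a separated sequence of letters. We use the same symbol for a word and its product, the empty word having product $1$.

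\begin{lem}\label{lem:basis}
The words form an orthonormal basis of $\cN$.
\end{lem}
\begin{proof}
We show by induction on the length of a summand that its words form an orthonormal basis of it. The summand is spanned by its letters and by separated products of shorter elements. Expand each shorter factor in words. The outer ends of the first and last letters of such a word contain the corresponding ends of the factor. So the resulting sequences of letters are still separated, and the words span.

By construction, letters are orthonormal and are orthogonal to words with more than one letter. It remains to compare two words $\zeta\beta$ and $\zeta'\beta'$ in our summand, where $\zeta,\zeta'$ are letters and $\beta,\beta'$ are nonempty words. Write
\[
\zeta'^*\zeta=\ip\zeta{\zeta'}1+\sum\eta,
\]
where $\eta$ runs over the nonzero pure components. Then
\[
\ip{\zeta\beta}{\zeta'\beta'}=\ip\zeta{\zeta'}\ip\beta{\beta'}+\sum\ip{\eta\beta}{\beta'} .
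\]
By induction the first term has the required value. Suppose that $\ip{\eta\beta}{\beta'}\ne0$ for some $\eta$. We have
\begin{equation}\label{eq:triple}
\tau(\zeta'\eta\zeta^*)=\ip{\zeta'\eta}\zeta=\ip\eta\eta\ne0 .
\end{equation}
Pure elements have trace zero. So by Lemma~\ref{lem:ends}(a), either $R(\eta)$ meets $R(\zeta)$ or $L(\eta)$ meets $R(\zeta')$. Exchanging the two words replaces $\eta$ by $\eta^*$, so we may assume the former.

By (\ref{eq:sep}), $R(\eta)$ is disjoint from $L(\beta)$. Hence $\eta\beta$ is pure, and its summand must be that of $\beta'$. This gives $L(\beta')\subseteq L(\eta)$, and shows that $\eta$ is shorter than $\beta'$. By (\ref{eq:sep}) again, $L(\eta)$ is disjoint from $R(\zeta')$. Hence $\zeta'\eta$ is pure, and by (\ref{eq:triple}) its summand is that of $\zeta$. This gives $R(\zeta)\subseteq R(\eta)$.

For every word $\omega$ in the summand of $\eta$, the right end of the last letter of $\omega$ therefore contains $R(\zeta)$. So $\omega\beta$ is a word, lying in the summand of $\beta'$. Expand $\eta$ in words and apply the induction hypothesis. Since $\ip{\eta\beta}{\beta'}\ne0$, the word $\beta'$ equals $\omega\beta$ for some nonempty $\omega$ in the summand of $\eta$ with $\ip\eta\omega\ne0$. Now $\zeta'\omega$ is an initial segment of the word $\zeta'\beta'$ with at least two letters, so it is orthogonal to the letter $\zeta$. This contradicts $\ip\zeta{\zeta'\omega}=\ip{\zeta'^*\zeta}\omega=\ip\eta\omega$.
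\end{proof}

\subsection{Passing to the finite graph}

A bar denotes the image modulo $\Gamma$. Let $\bar\delta(X,Y)$ be the diameter of the image of $X\cup Y$ in the metric of $G$. Then $\bar\delta\le\delta$. Since the girth is at least $20r$, we also have:
\begin{itemize}
\item[(G1)] if $\delta(X,Y)<10r$, then $\bar\delta(X,Y)=\delta(X,Y)$;
\item[(G2)] if $\gamma\in\Gamma$ and $\delta(X,Y),\delta(X,\gamma Y)<10r$, then $\gamma=1$.
\end{itemize}
A \emph{$G$-word} is a finite sequence of $\Gamma$-orbits of letters in which consecutive terms satisfy $\bar\delta(R(\zeta_i),L(\zeta_{i+1}))>3r$. Let $\mathcal F$ be the inner product space with the $G$-words as an orthonormal basis, and let $\Omega\in\mathcal F$ be the empty $G$-word.

Let $\omega=\zeta_1\cdots\zeta_m$ be a word and let $u,v$ be vertices of $T$. The \emph{gaps} of $(u,\omega,v)$ are the $m+1$ pairs
\[
\big(\{u\},L(\zeta_1)\big),\quad\big(R(\zeta_1),L(\zeta_2)\big),\quad\ldots,\quad\big(R(\zeta_m),\{v\}\big).
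\]
If $m=0$, the only gap is $(\{u\},\{v\})$. The triple is \emph{$D$-faithful} if each gap satisfies $\bar\delta=\delta$ or $\bar\delta\ge D$. When $D>3r$, this implies that $\bar\omega$ is a $G$-word.

Every $G$-word, together with any two vertices of $G$, has a $7r$-faithful lift. Indeed, lift the terms from left to right so that the distance between the two sides of each gap is the same in $T$ as in $G$. A gap with $\bar\delta<7r$ then has $\delta<9r$, and (G1) applies.

\begin{lem}\label{lem:local}
Let $5r\le D\le7r$, let $(u,\omega,v)$ be $D$-faithful, and let $a\in\cA_u$. Write $a\omega=\sum c_\xi\xi$ as a sum over words with nonzero coefficients. Then
\begin{itemize}
\item[(a)] each triple $(u,\xi,v)$ is $(D-r)$-faithful;
\item[(b)] the $G$-words $\bar\xi$ are distinct;
\item[(c)] $\sum c_\xi\bar\xi$ depends only on $\bar\omega$, on $\bar u$, and on $a$ as an element of $\cA_{\bar u}$.
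\end{itemize}
The mirror statements hold for $\omega b$ with $b\in\cA_v$.
\end{lem}
\begin{proof}
The \emph{tail} of a word is the right end of its last letter, or $\{u\}$ if the word is empty. By Lemma~\ref{lem:ends}(b) and (\ref{eq:system}), for any word $\omega_1$, the tail of each word occurring in $a\omega_1$ meets the tail of $\omega_1$. Replacing one side of a gap by an end that meets it changes $\delta$ and $\bar\delta$ by at most $r$. This gives the following rule.
\begin{quote}
Suppose that a word is split as $\omega_1\omega_2$, where either $\omega_2$ is empty or the gap at the split has width greater than $4r$. Then the expansion of $a\omega_1\omega_2$ is obtained by appending $\omega_2$ to each word in the expansion of $a\omega_1$. At the split, $\delta$ and $\bar\delta$ change by at most $r$.
\end{quote}
Split $\omega=\omega_1\omega_2$ at the first gap of width at least $D$, or at the last gap if there is none. Then each $\xi$ has the form $\xi_1\omega_2$, where $\xi_1$ occurs in $a\omega_1$.

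Every gap in front of a letter of $\xi_1$ has width less than $D+r$. Otherwise the rule would show that every word in $a^*\xi_1$ has a gap of width at least $D$ in front of one of its letters. But $\omega_1$ has no such gap, and it occurs in $a^*\xi_1$ because $\ip{a^*\xi_1}{\omega_1}=\ip{\xi_1}{a\omega_1}\ne0$.

By (G1), these gaps satisfy $\bar\delta=\delta$. The gap at the split originally had $\bar\delta\ge D$ or $\delta<D$. It now has $\bar\delta\ge D-r$ or $\delta<D+r$, and in the second case (G1) applies. Later gaps are unchanged. This proves (a). By (G2), the letters of $\xi_1$ are determined successively by $u$ and their orbits, which proves (b).

For (c), take two $5r$-faithful lifts and split both using $D=5r$. In either lift, a gap has $\delta<D$ exactly when it has $\bar\delta<D$, so the splits occur in the same position. After a deck transformation the two lifts have the same vertex $u$, and by (G2) they then have the same $\omega_1$. Both therefore give $\sum c_\xi\bar\xi_1\bar\omega_2$.
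\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
For $a\in\cA_{\bar u}$, define a linear operator on $\mathcal F$ by
\[
\lambda_{\bar u}(a)\,\bar\omega=\sum c_\xi\bar\xi ,
\]
using any $5r$-faithful lift. This is well defined by Lemma~\ref{lem:local}. Define $\rho_{\bar v}(b)$ from right multiplication in the same way. We drop the subscripts.

If we start with a $7r$-faithful lift, then after one multiplication all triples are $6r$-faithful. A second multiplication can therefore be computed in $\cN$ without changing lifts. Associativity in $\cN$ gives
\[
\lambda(a)\lambda(a')=\lambda(aa'),\qquad\lambda(a)\rho(b)=\rho(b)\lambda(a)
\]
for $a,a'\in\cA_{\bar u}$ and $b\in\cA_{\bar v}$. Replacing $u$ by a neighbor also leaves a $7r$-faithful triple $6r$-faithful, by (G1). So the two definitions of $\lambda$ on an edge algebra agree. Clearly $\lambda(1)$ is the identity.

Suppose that $\bar\xi$ occurs in $\lambda(a)\bar\omega$. By Lemma~\ref{lem:local}, its coefficient is $\ip{a\omega}\xi$ for a $6r$-faithful lift $\xi$. Then $\omega$ occurs in $a^*\xi$ with the conjugate coefficient. By Lemma~\ref{lem:local}(b), this is also the coefficient of $\bar\omega$ in $\lambda(a^*)\bar\xi$. The argument is symmetric in the two $G$-words, so $\lambda(a)^*=\lambda(a^*)$. Likewise $\rho(b)^*=\rho(b^*)$. In particular $\lambda$ sends unitaries to unitaries, so all $\lambda(a)$ are bounded. Let $\mathcal M$ be the $C^*$-algebra they generate on the completion of $\mathcal F$.

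Finally, the lift $(u,1,u)$ shows that $\lambda(a)\Omega=\rho(a)\Omega$. If $x$ is a product of generators of $\mathcal M$, then
\[
\ip{x\lambda(a)\Omega}\Omega=\ip{\rho(a)x\Omega}\Omega=\ip{x\Omega}{\rho(a^*)\Omega}=\ip{x\Omega}{\lambda(a^*)\Omega}=\ip{\lambda(a)x\Omega}\Omega .
\]
Hence $x\mapsto\ip{x\Omega}\Omega$ is a tracial state on $\mathcal M$.
\end{proof}

\subsection{Pairwise independent local algorithms}

We now construct local systems of commutative algebras. At any time, each vertex $v$ has a \emph{view} $X_v$, a random variable taking finitely many values. Each edge $e=uv$ has a variable $X_e$, which can be read from $X_u$ and from $X_v$ and has the same law in both cases. We do not assume that the views have a joint law on the whole graph. Initially all variables are constant.

\begin{dfn}[Round]\label{def:round}
In a round, the variable of $e=uv$ becomes $X'_e=(X_u,X_v)$, where the two views agree on $X_e$ and are conditionally independent given $X_e$. The new view $X'_v$ consists of $X_v$, of the views $X_u$ of all neighbors, and possibly of auxiliary variables. Its law may be chosen freely, subject to two conditions:
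\begin{itemize}
\item[(P1)] for each edge $e=uv$, the pair $(X_u,X_v)$ has the law of $X'_e$;
\item[(P2)] given $X_v$, the views $X_u$ of the neighbors are pairwise independent.
\end{itemize}
\end{dfn}

With mutual independence in (P2), this would be an ordinary randomized local algorithm. Let $\cA_v$ and $\cA_e$ be the algebras of functions on the supports of $X_v$ and $X_e$, with expectation as trace.

\begin{lem}\label{lem:rounds}
If the girth exceeds $2t$, then after $t$ rounds these algebras form a local system of range $2t$.
\end{lem}
\begin{proof}
The case $t=0$ is trivial. Suppose that (\ref{eq:system}) holds before a round, and let $e=uv$. Conditional independence makes $\cA_u\ominus\cA_e$ orthogonal to $\cA_v$ inside $\cA'_e$. Let $\cH'_e$ be the orthogonal complement of $\cA_u+\cA_v$ in $\cA'_e$. Then
\[
\cA'_e=\C1\oplus\bigoplus_{S\cap e\ne\emptyset}\cH_S\oplus\cH'_e,\qquad
\cA'_e\ominus\cA_v=\bigoplus_{S:\,u\in S,\ v\notin S}\cH_S\oplus\cH'_e .
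\]
Functions in $\cA'_e\ominus\cA_v$ have conditional mean zero given $X_v$. By (P2), these spaces are orthogonal for different edges $e$ at $v$. Let $S^+$ consist of $S$ and all edges meeting $S$; it is a subtree by the girth assumption. We obtain
\[
\cA'_v=\C1\oplus\bigoplus_{S^+\ni v}\cH_S\oplus\bigoplus_{e\ni v}\cH'_e\oplus\cH'_v,
\]
where $\cH'_v$ is the remaining orthogonal complement. Give $\cH_S$, $\cH'_e$ and $\cH'_v$ the indices $S^+$, $e$ and $\{v\}$, and add together spaces with equal indices. This is (\ref{eq:system}), with the range increased by $2$.
\end{proof}

\begin{cor}\label{cor:transfer}
Suppose that after $t$ rounds each vertex computes a color in $[c]$ from its view, and that for each edge $e$ the two colors differ with probability $1$ under the law of $X'_e$. If $G$ has girth at least $40(t+1)$, then $\chi_{qc}(G)\le c$.
\end{cor}
\begin{proof}
Run one more round, with mutually independent messages. Let $f_{v,j}$ be the indicator function of the event that $v$ has color $j$. For $e=uv$, both $f_{u,j}$ and $f_{v,j}$ now lie in $\cA_e$, and their product is zero. Apply Theorem~\ref{thm:glue} and put $P_{v,j}=\lambda_v(f_{v,j})$.
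\end{proof}

We use the freedom in (P2) in just one way. Suppose that each neighbor $u$ has a bit that is a function of $X_u$. Given $X_v$, choose any pairwise independent coupling of these bits with the correct conditional means. Then sample each $X_u$ independently from its conditional law given $X_v$ and its own bit. This satisfies (P1) and (P2). We need two couplings.

\begin{lem}\label{lem:couple}
Let $s\ge0$ be an integer.
\begin{itemize}
\item[(a)] If $0<\theta\le1$ and $s\le1/\theta$, there are pairwise independent bits $y_1,\ldots,y_s$ of mean $\theta$, and a bit $z$ of mean $\theta^2$, such that all $y_i$ equal $1$ when $z=1$, and at most one equals $1$ when $z=0$.
\item[(b)] Let $0\le p\le1$, $\nu=sp$ and $h=\max\{1,\sqrt\nu\}$. There are $s$ pairwise independent bits of mean $p$ whose sum $Z$ always satisfies $|Z-\nu|<h+1$.
\end{itemize}
\end{lem}
\begin{proof}
(a) With probability $\theta^2$ set all bits, including $z$, to $1$. For each $i$, with probability $\theta-\theta^2$ set only $y_i$ to $1$. Otherwise set all bits to $0$. This is possible because $\theta^2+s(\theta-\theta^2)\le1$.

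(b) Assume $s\ge1$, and let $\alpha=\max\{0,\lfloor\nu-h\rfloor\}$ and $\beta=\min\{s,\lceil\nu+h\rceil\}$. The law on $\{\alpha,\beta\}$ with mean $\nu$ has variance
\[
(\nu-\alpha)(\beta-\nu)\ge\min\{\nu,h\}\cdot\min\{s-\nu,h\}\ge\nu(1-p).
\]
The law on $\{\lfloor\nu\rfloor,\lceil\nu\rceil\}$ with mean $\nu$ has the least variance of any integer law with this mean. So some mixture of the two has the binomial mean and variance. Draw $Z$ from this mixture and set a uniformly random $Z$-subset of the bits to $1$. By symmetry, each bit is $1$ with probability $p$ and each pair with probability $p^2$.
\end{proof}

\subsection{The coloring algorithm}

Here is the source of the square root. Suppose that a color class has density about $\theta$, and that its members leave with probability $\theta$ in each step. A vertex outside has about $\theta\Delta$ neighbors in the class, and may join if they all leave at once. With independent choices this is extremely unlikely. By Lemma~\ref{lem:couple}(a), however, it can have probability $\theta^2$ as long as $\theta\Delta\le1/\theta$. This rate is enough to replace the departing members, so classes of density about $1/\sqrt\Delta$ can be sustained. Lemma~\ref{lem:couple}(b) makes the necessary estimates hold with certainty.

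\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm runs in phases. At the start of a phase, suppose that each remaining vertex has at most $d$ remaining neighbors, where $d$ is at least a large absolute constant $d_0$. Only the remaining vertices take part, and ``neighbor'' refers to them. All messages for which we specify no coupling are independent. Put
\[
\theta=\frac6{\sqrt d},\qquad m=\Big\lfloor\frac1{42\theta}\Big\rfloor,\qquad q=\Big\lceil\frac d{24m}\Big\rceil .
\]
Both $m$ and $q$ have order $\sqrt d$. The phase consists of $q$ \emph{runs}, each of $m$ \emph{steps}. A vertex is \emph{fresh}, \emph{active} or \emph{spent}, and all vertices begin the phase fresh. A step consists of three rounds.
\begin{enumerate}
\item Each vertex learns the status of its neighbors. Each active vertex $u$ draws an independent auxiliary bit $y_u$ of mean $\theta$.
\item Each vertex $v$ receives the bits $y_u$ of its active neighbors. If $v$ is fresh, it uses coupling (a), which produces an auxiliary bit $z_v$. Otherwise it uses coupling (b).
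\item Each vertex receives the bits $z_u$ of its fresh neighbors, using coupling (b).
\end{enumerate}
After the third round, active vertices with $y_u=1$ \emph{leave} and become spent, while fresh vertices with $z_u=1$ \emph{join} and become active. At the end of a run, the active vertices form a new \emph{class} and are removed.

\emph{The couplings exist.} In the second round each $y_u$ has conditional mean $\theta$ given the view of $v$. In the third round, Definition~\ref{def:round} says that the conditional mean of $z_u$ is its mean given the views of $u$ and $v$ after the first round. By the way $u$ sampled its messages, this mean is
\begin{equation}\label{eq:mean}
\theta^2\ \text{ if $v$ is not active},\qquad\theta y_v\ \text{ if $v$ is active}.
\end{equation}
It is the same for all fresh neighbors, so coupling (b) applies. Since $d\theta^2=36$, at most $42$ neighbors of $v$ join in any step during which $v$ is not active. A vertex that has not been active in the current run therefore has at most $42m\le1/\theta$ active neighbors. So, by induction on the steps, coupling (a) is available to every fresh vertex.

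The assertions below hold with probability $1$ in the view of each vertex $v$. This view records the histories of $v$ and its neighbors. By (P1), it also inherits every property that holds with probability $1$ in a view it has received.

\emph{Each class has maximum degree at most $42$.} When a vertex joins, all its active neighbors leave in the same step. Thus adjacent members of a class must have joined in the same step, and at most $42$ neighbors of $v$ join together with $v$.

\emph{The remaining degree drops.} Let $v$ remain at the end of the phase. It has joined in at most one run. Call that run \emph{exceptional} and the others \emph{ordinary}.

Suppose that $v$ ends with at least $d/2$ fresh neighbors. In each step of an ordinary run, the conditional mean of the number of joining neighbors was then at least $18$. So more than $18-\sqrt{18}-1$ of them, that is, at least $13$, joined. In total at least $13(q-1)m\ge13d/24-13m>d/2$ neighbors ceased to be fresh, which is impossible. Hence $v$ ends with fewer than $d/2$ fresh neighbors.

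In each step of an ordinary run, at most two neighbors leave. Indeed, either $v$ uses coupling (a) with $z_v=0$, or it uses coupling (b) with $\nu\le1$. In the exceptional run, (\ref{eq:mean}) shows that at most $42$ neighbors join in each step, apart from the single step in which $v$ leaves, when $O(\theta d)$ may join. So only $O(\sqrt d)$ neighbors join, or leave, during that run. Thus $v$ ends with at most
\[
2qm+O(\sqrt d)=d/12+O(\sqrt d)
\]
spent neighbors. For $d\ge d_0$, it has at most $2d/3$ remaining neighbors in all.

\emph{Completing the coloring.} Run phases with $d=\Delta,\frac23\Delta,(\frac23)^2\Delta,\ldots$ as long as $d\ge d_0$. A phase takes $3qm=O(d)$ rounds and creates $O(\sqrt d)$ classes. In total we use $O(\Delta)$ rounds and $O(\sqrt\Delta)$ classes. The vertices left over form one more class, of maximum degree less than $d_0$.

Fix a classical proper $(\Delta+1)$-coloring of $G$ to serve as a schedule. In the $i$th of $\Delta+1$ further rounds, each vertex with schedule color $i$ chooses the least positive integer not yet chosen by a neighbor in its class. These integers are bounded by an absolute constant. The pair consisting of the class and the integer is a proper coloring with $O(\sqrt\Delta)$ colors, computed in $O(\Delta)$ rounds. Corollary~\ref{cor:transfer} completes the proof.
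\end{proof}

\begin{rem}
Nothing in Corollary~\ref{cor:transfer} is special to coloring. The same proof applies to any problem in which vertices output labels subject to constraints on the edges.
\end{rem}

\section{Implications for quantum chromatic numbers}

\subsection{Random regular graphs}

\begin{thm}\label{thm:regular}
Fix $d\ge3$, and let $G$ be a uniformly random $d$-regular graph on $n$ vertices. Then a.a.s.
\[
\frac{\sqrt d}2\le1+\frac{\mu_1}{|\mu_n|}\le\chi_{qc}(G)\le C\sqrt d+1 .
\]
\end{thm}
\begin{proof}
Friedman \cite{friedman} proved that for each $\varepsilon>0$, a.a.s.\ $|\mu_n|\le2\sqrt{d-1}+\varepsilon$. With Lemma~\ref{lem:hoffman} this gives the lower bounds. A.a.s.\ no subgraph of bounded size has more edges than vertices \cite{bollobas}. So the cycles shorter than $Cd$ are disjoint, and no edge joins two of them. Remove one vertex from each. The removed vertices are independent and receive one extra color, and Theorem~\ref{thm:main} applies to the rest.
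\end{proof}

By comparison, a.a.s.\ $\chi(G)=(1+o_d(1))\,d/(2\ln d)$ \cite{fl}. So for large fixed $d$, almost every $d$-regular graph has $\chi/\chi_{qc}$ of order $\sqrt d/\ln d$.

\subsection{Sparse Erd\H{o}s--R\'enyi graphs}

\begin{thm}\label{thm:gnp}
There is an absolute constant $c_0>0$ such that, for every sufficiently large fixed $d$, a.a.s.
\[
c_0\sqrt d\le\chi_{qc}\big(G(n,d/n)\big)\le C\sqrt{2d}+4 .
\]
\end{thm}
\begin{proof}
Coja-Oghlan \cite{coja} proved that a.a.s.\ $\vartheta(\overline G)\ge c_0\sqrt d$, so the lower bound follows from Lemma~\ref{lem:hoffman}. Let $U$ be the set of vertices that have degree greater than $2d$ or lie on a cycle shorter than $2Cd$. The degree distribution converges to the Poisson law of mean $d$, and the expected number of short cycles is bounded. Hence a.a.s.\ $|U|\le2e^{-d/3}n\le n/(100d^2)$. The expected number of sets of $s\le n/(100d^2)$ vertices that span at least $2s$ edges is at most
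\[
\sum_{1\le s\le n/(100d^2)}\Big(\frac{en}s\Big)^s\Big(\frac{esd}{4n}\Big)^{2s}=\sum_{1\le s\le n/(100d^2)}\Big(\frac{e^3d^2s}{16n}\Big)^s=o(1).
\]
So a.a.s.\ $G[U]$ is $3$-degenerate, and hence $4$-colorable. Apply Theorem~\ref{thm:main} to $G-U$.
\end{proof}

Here too the chromatic number is a.a.s.\ $(1+o_d(1))\,d/(2\ln d)$ \cite{luczak}.

\subsection{Ramanujan graphs}

If $G$ is $d$-regular with girth at least $Cd$ and $|\mu_n|\le2\sqrt{d-1}$, then Lemma~\ref{lem:hoffman} and Theorem~\ref{thm:main} give $\sqrt d/2\le\chi_{qc}(G)\le C\sqrt d$. This covers all sufficiently large non-bipartite Ramanujan graphs of a given degree constructed by Lubotzky, Phillips and Sarnak \cite{lps}, whose girth tends to infinity. In particular, no assumption on the girth can improve the order of the bound in Theorem~\ref{thm:main}.

\subsection{Finite-dimensional colorings}\label{sec:finite}

Theorems~\ref{thm:regular} and~\ref{thm:gnp} limit the search for better lower bounds on $\chi_q$. Any bound whose proof remains valid in an algebra with a tracial state is $O(\sqrt d)$ on these graphs. This applies to every level of the semidefinite hierarchy for $\chi_{qc}$ in \cite{paulsen}. A proof of the conjecture of Cameron \emph{et al} for sparse random graphs would therefore have to use finite dimension in an essential way. It would also show that almost all such graphs have $\chi_{qc}<\chi_q$. The known graphs with this property \cite{harris} are obtained from counterexamples to Tsirelson's problems.

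\section{Open questions}

We have not tried to optimize $C$. Is Hoffman's bound asymptotically exact, so that a random $d$-regular graph has $\chi_{qc}=(\frac12+o_d(1))\sqrt d$?

Our girth requirement grows with the degree. Does $\chi_{qc}=O(\sqrt\Delta)$ hold for some fixed girth, or even for all triangle-free graphs?

Finally, can the algebra in Theorem~\ref{thm:glue} be chosen finite-dimensional when the girth is large enough? If so, the bounds $O(\sqrt d)$ above would hold for $\chi_q$, and the conjecture of Cameron \emph{et al} would fail for sparse random graphs.

\end{document}
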